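\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ds}{\mathfrak{ds}}
\newcommand{\ls}{\mathfrak{ls}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\bL}{\overline{\Lambda}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{definition}
\newtheorem*{defi}{Definition}
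\newtheorem*{ex}{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{coro}{Corollary}

\title{The depth four term of the period polynomial relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Each cusp form of weight $k$ on $\SL_2(\Z)$ gives a combination of Poisson brackets in the double shuffle Lie algebra whose terms of depth two and three cancel. To the same cusp form, Brown attached an explicit solution of the linearized double shuffle equations in depth four, and he conjectured that these solutions are the missing generators of the depth-graded Lie algebra. We prove that they form a basis of its generators in depth four. We also prove that for a Hecke eigenform $g$, the depth four term of the combination of brackets equals Brown's element times $\pi^2L(g,k-3)/(2L(g,k-1))$, modulo brackets. Both elements are identified with boundary classes of $\GL_4(\Z)$, and are compared through the constant term of an Eisenstein series.
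\end{abstract}

\maketitle

\section{Introduction and background}

We describe three objects attached to a cusp form: its restricted period polynomial, an element of the double shuffle Lie algebra $\ds$, and an explicit polynomial found by Brown. Baumard and Schneps \cite{BS} showed that the cancellation of the second in depth two is dual to the Gangl--Kaneko--Zagier relations between double zeta values. Our aim is to compute the first term which does not cancel, and to express it by means of the third.

\subsection{Restricted period polynomials and critical values}

Throughout, $k\ge12$ is even and $n=k-4$.

\begin{defi}
The space $E_k$ consists of the homogeneous $P\in\Q[X,Y]$ of degree $k-2$ which are even in each variable, antisymmetric, divisible by $XY$, and satisfy $P(a,b)+P(b,c)+P(c,a)=0$ whenever $a+b+c=0$.
\end{defi}

For $g\in S_k(\SL_2(\Z))$, write the even part of $\int_0^{i\infty}g(z)(Yz-X)^{k-2}\dd z$ as $c_0Y^{k-2}+c_2X^2Y^{k-4}+\cdots$. Deleting the two extreme terms gives a polynomial $P_g$, and $g\mapsto P_g$ is an isomorphism onto $E_k\otimes\C$ \cite{KZ}. For a normalized Hecke eigenform $g$ we set
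\begin{equation}\label{lambda}
\lambda(g)=\frac{\pi^2}{2}\,\frac{L(g,k-3)}{L(g,k-1)}=-\frac{c_2}{4c_0}.
\end{equation}
Both $L$-values are given by convergent Euler products, so $\lambda(g)$ is finite and non-zero.

\subsection{Period polynomial elements and the linearized equations}

The Lie algebra $\ds\subset\mathrm{Lie}[x,y]$ carries the Poisson bracket $\{F,G\}=[F,G]+D_FG-D_GF$, where $D_F(x)=0$ and $D_F(y)=[y,F]$. We encode the depth $r$ word $\ad_x^{m_1}(y)\cdots\ad_x^{m_r}(y)$ by the monomial $u_1^{m_1}\cdots u_r^{m_r}$, and we put $u_0=-u_1-\cdots-u_r$. For $F,G$ of depths $r,s$ we then have
\begin{equation}\label{DF}
D_FG=\sum_{i=1}^{s}G(\ldots,u_i+\cdots+u_{i+r},\ldots)\bigl(F(u_{i+1},\ldots,u_{i+r})-F(u_i,\ldots,u_{i+r-1})\bigr).
\end{equation}
This formula extends the bracket to rational functions.

A function of $r$ variables is \emph{alternal} if its sum over the shuffles of any two non-empty complementary lists of variables is zero. The \emph{linearized double shuffle equations} require a function to be
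\begin{enumerate}[(a)]
\item alternal in $u_1,\ldots,u_r$, and
\item alternal in $v_1,\ldots,v_r$, where $v_i=u_1+\cdots+u_i$.
\end{enumerate}
In depth one they require it to be even. The non-constant homogeneous polynomial solutions span a Lie algebra $\ls$, which contains the depth-graded of $\ds$. We write $\ls_{k,r}$ for its part of weight $k$ and depth $r$, and $\bb_k=\ls_{k,4}\cap\{\ls,\ls\}$. In depths two and three $\ls$ is generated by the $u_1^{2i}$ \cite{Gon1,Br1}, so $\bb_k$ is spanned by fourfold brackets of these.

Choose $f_{2i+1}\in\ds_{2i+1}$ with depth one term $u_1^{2i}$, for each $i\ge1$. If $P=\sum a_{ij}X^{2i}Y^{2j}$ lies in $E_k$, then the \emph{period polynomial element}
\[
\sum_{i<j}a_{ij}\,\{f_{2i+1},f_{2j+1}\}
\]
vanishes in depth two \cite{Iha,Sch}, and in depth three by parity. We denote its depth four term by $\rho_P\in\ls_{k,4}$.

\subsection{Brown's exceptional elements}

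For $P\in E_k$, Brown \cite{Br1} defined the element
\begin{equation}\label{eP}
e_P=\pm\sum_{i\in\Z/5}\left(\frac{P(u_i,u_{i+2})}{u_iu_{i+2}}+\frac{u_{i+3}\,P(u_i,u_{i+1})}{u_iu_{i+1}(u_i+u_{i+1})}\right)\in\ls_{k,4}.
\end{equation}
He computed that
\begin{equation}\label{wt12}
\rho_P=\tfrac{691}{144}\,e_P\qquad\text{for }P\in E_{12}.
\end{equation}
The overall sign in (\ref{eP}) reflects conventions for the bracket, and we fix it once and for all so that (\ref{wt12}) holds.

Brown's explicit form of the Broadhurst--Kreimer conjecture \cite[Conjectures 1 and 2]{Br1} says that $\ls$ and the depth-graded motivic Lie algebra are both generated by the $u_1^{2i}$ and the $e_P$, subject only to the period polynomial relations. He left three questions open in depth four:
\begin{itemize}
\item Are the $e_P$ non-zero modulo brackets?
\item How are they related to the $\rho_P$, for which he gave a formula in \cite{Br2}?
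\item Are they motivic?
\end{itemize}
He reports in \cite{Br1} that Yasuda conjectured an answer to the second question in terms of critical $L$-values. We have not seen Yasuda's formulation.

Theorem \ref{main} and its corollaries answer all three questions in every weight. We rely on Goncharov's theorem on the rank four modular complex \cite{Gon2} and on Horozov's computation of the cohomology of $\GL_4(\Z)$ \cite{Hor}. These control the size of $\ls_{k,4}$, but they do not locate $e_P$ or $\rho_P$ in it. The way in which a ratio of $L$-values arises from an Eisenstein class is due to Harder (see \cite{HR}), and the series we use is akin to Sczech's cocycle \cite{Scz}. Our results concern depth four; we do not prove the conjecture in higher depths.

\section{The modular complex and duality}\label{sec2}

We first translate $\ls_{k,4}$ into the homology of $\Gamma=\GL(\Lambda)$, where $\Lambda=\Z^4$. All modules are over $\Q$. We put $\OO=\Sym\Lambda_\Q$ and $W=\Sym^n\Lambda_\Q$.

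A \emph{polygon} in a lattice $M$ of rank $r$ is a tuple $(u_0,\ldots,u_r)$ of sum zero such that $u_1,\ldots,u_r$ is a basis. Its \emph{sides} are the $u_i$, its \emph{vertices} are $v_0=0,v_1,\ldots,v_r$, and its \emph{chords} are the differences of distinct vertices. Let $\D(M)$ be the space spanned by polygons modulo (a) and (b), or modulo $(u,-u)=(-u,u)$ if $r=1$. In $\D(M)$, polygons are invariant under rotation and under $u\mapsto-u$ \cite{Gon1}. Define
\[
\delta(u_0,\ldots,u_r)=\sum_{i\in\Z/(r+1)}\ \sum_{j=1}^{r-1}(*,u_{i+1},\ldots,u_{i+j})\wedge(*,u_{i+j+1},\ldots,u_{i+r}),
\]
where $*$ is the closing side. By (\ref{DF}), the transpose of $\delta$ is the Poisson bracket on rotation-invariant even functions.

Let $K_j$ be the sum of the spaces $\D(M_1)\wedge\cdots\wedge\D(M_{4-j})$ over all unordered decompositions $\Lambda=M_1\oplus\cdots\oplus M_{4-j}$. Then $\Hom_\Gamma(K_3,W)=\ls_{k,4}$. More generally, $\Hom_\Gamma(K_\bullet,W)$ is the weight $k$, depth four part of the chain complex of $\ls\oplus\Q$, where $\Q$ is the central constant in depth one. Let $\St$ be the Steinberg module of $\Lambda_\Q$. We use the following two results.

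\begin{thm}[{\cite[Theorem 4.11]{Gon2}}]\label{gon}
The complex $K_\bullet$ is quasi-isomorphic to the truncated Voronoi complex. That is, the following sequence is exact:
\[
0\to K_3\to K_2\to K_1\to K_0\to\St\to0.
\]
\end{thm}

\begin{thm}[\cite{Hor}]\label{hor}
The group $H^j(\Gamma,W\otimes\det)$ has dimension $1+\dim E_k$ for $j=3$, and is zero otherwise.
\end{thm}

The automorphism $\gamma\mapsto{}^t\gamma^{-1}$ exchanges $W$ and $W^*$, so the same holds for homology. Borel--Serre duality \cite{BoS,PS} gives, for every $\Gamma$-module $U$,
\begin{equation}\label{dual}
\Ext^j_\Gamma(\St,U)\simeq H_{6-j}(\Gamma,U\otimes\det).
\end{equation}

Let $\widetilde K_2$ be obtained from $K_2$ by replacing each $\D(M)$ of rank three by the free space on its polygons. The modules $K_0,K_1,\widetilde K_2$ have bases, whose elements we call \emph{cells}, that $\Gamma$ permutes up to sign with finite stabilizers. Hence they are projective. Put
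\[
Z=\ker(\widetilde K_2\to K_1),\qquad \mathcal R=\ker(\widetilde K_2\to K_2).
\]
Then $Z/\mathcal R=K_3$, and $\Ext^3_\Gamma(\St,U)$ is $\Hom_\Gamma(Z,U)$ modulo the maps which extend to $\widetilde K_2$. We thus obtain an injection
\begin{equation}\label{inj}
\ls_{k,4}/\bb_k\hookrightarrow\Ext^3_\Gamma(\St,W),\qquad F\mapsto[F].
\end{equation}
For a pentagon $x$, we write $\tilde\delta x\in Z$ for the element given by the formula for $\delta$.

\medskip
Next we define boundary classes. A \emph{plane} is a direct summand $\Pi\subset\Lambda$ of rank two. Put $\bL=\Lambda/\Pi$. The stabilizer $\Gamma_\Pi$ is an extension of $L=\GL(\Pi)\times\GL(\bL)$ by $N=\Hom(\bL,\Pi)$. Let $\St_L=\St(\Pi)\otimes\St(\bL)$. There is a residue map $\St\to\Ind_{\Gamma_\Pi}^\Gamma\St_L$. Its $\Pi$-component sends a basis $[a,b,s,t]$ to $[a,b]\otimes[\bar s,\bar t]$ if $a,b\in\Pi$, and to zero if no two of the vectors lie in $\Pi$. Inducing, pulling back by the residue and summing over planes gives
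\[
\bd:\Ext^j_{\Gamma_\Pi}(\St_L,U)\to\Ext^j_\Gamma(\St,U)
\]
for every $\Gamma$-module $U$.

The group $\Gamma_\Pi$ is also a rational duality group of dimension $6$, with dualizing module $\St_L\otimes\det$. By (\ref{dual}) and Shapiro's lemma,
\[
\Hom_\Gamma(\St,\Ind\St_L)=\mathrm{End}_L(\St_L)=\Q.
\]
So the residue is a non-zero multiple of the map which induces the Shapiro isomorphism. Up to this fixed factor, $\bd$ is therefore the natural map $H_{6-j}(\Gamma_\Pi,U\otimes\det)\to H_{6-j}(\Gamma,U\otimes\det)$.

Let $\Sigma$ be the affine space of projections $p:\Lambda_\R\to\Pi_\R$, a torsor under $N_\R$. The cohomology of $N$ in a unipotent module is computed by $N_\R$-invariant forms on $\Sigma$. The symmetric space $\mathcal X$ of metrics on $\Lambda_\R$ up to scale is $\Sigma\times\mathbb H(\Pi)\times\mathbb H(\bL)\times\R_{>0}$, where $p$ is the orthogonal projection and $\mathbb H$ denotes a hyperbolic plane.

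\begin{lem}\label{pair}
We have $\Ext^3_{\Gamma_\Pi}(\St_L,W)=\Ext^1_L(\St_L,H^2(N,W))$. Let $\iota$ be an equivariant map from an $L$-module $U$ to the closed invariant $W$-valued $2$-forms on $\Sigma$. Let $z\in\Ext^1_L(\St_L,U)$, and let $\E$ be a closed $\Gamma$-invariant $3$-form on $\mathcal X$ with values in $W^*\otimes\det$. Then, up to a non-zero factor independent of $k$,
\[
\langle\bd\,\iota_*z,\E\rangle=\Bigl\langle z,\int_{N\backslash\Sigma}\iota\wedge\E\Bigr\rangle .
\]
On the right, $\Ext^1_L(\St_L,U)=H_1(L,U\otimes\det)$ is paired with a closed $1$-form.
\end{lem}

\begin{proof}
By Kostant's theorem \cite{Kos}, each component of $H^q(N,W)$ contains a weight which is an extremal weight of $W$ plus $q$ weights of $N^*$. Since $n$ is even, the central element $(1,-1)\in L$ acts on $H^q(N,W)$ by $(-1)^q$. The same holds for $W^*$. Hence only even $q$ contribute to the Hochschild--Serre spectral sequences. As $L$ has rational cohomological dimension $2$, only the bidegree $(1,2)$ remains in total degree $3$. The formula follows from the description of $\bd$ above and the multiplicativity of these spectral sequences.
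\end{proof}

We need two maps $\iota$. Choose bases $a,b$ of $\Pi$ and $s,t$ of $\bL$. Let $s_p,t_p$ be the lifts of $s,t$ to $\ker p$, and write
\[
\dd s_p=a\alpha_1+b\alpha_2,\qquad \dd t_p=a\beta_1+b\beta_2 .
\]
For $\xi,\xi'\in\Pi^*$ put
\[
\eta(\xi\xi')=\xi(\dd s_p)\wedge\xi'(\dd t_p)+\xi'(\dd s_p)\wedge\xi(\dd t_p),\qquad
\theta(\xi)=s_p\,\xi(\dd t_p)-t_p\,\xi(\dd s_p),
\]
and extend $\Sym\Pi$-linearly. These forms are invariant and depend only on the orientation of $\bL$. The forms $\eta$ are closed, and
\begin{equation}\label{dtheta}
\dd\theta(m)=\eta(Im),\qquad I=aa^*+bb^*.
\end{equation}
The substitution $a^*\mapsto b$, $b^*\mapsto-a$ identifies $\Sym^n\Pi\otimes\Sym^2\Pi^*$, modulo multiples of $I$, with $\Sym^{k-2}\Pi$. Composing $\eta$ with the $\SL(\Pi_\R)$-equivariant section gives a map $\iota_1$ on $U_1=\Sym^{k-2}\Pi\otimes\det_{\bL}$.

For $Q\in\Sym^{k-2}\bL$, put $Q_p=Q(s_p,t_p)$ and $\mu_i=Q_s\alpha_i+Q_t\beta_i$, where subscripts on $Q$ denote derivatives taken at $(s_p,t_p)$. Set
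\[
\iota_2(Q)=Q_{ss}\,\alpha_1\wedge\alpha_2+Q_{st}\,(\alpha_1\wedge\beta_2+\beta_1\wedge\alpha_2)+Q_{tt}\,\beta_1\wedge\beta_2 .
\]
This defines $\iota_2$ on $U_2=\det_\Pi\otimes\Sym^{k-2}\bL$, and
\begin{equation}\label{cech}
\dd Q_p=a\mu_1+b\mu_2,\qquad \dd\mu_1=-b\,\iota_2(Q),\qquad\dd\mu_2=a\,\iota_2(Q).
\end{equation}

For $M$ of rank two, $\St(M)$ has the projective resolution $T_1(M)\to T_0(M)$ by oriented Farey triangles and edges. A polynomial $P\in E_k$ defines a map $\widehat P:\St(M)\to\Sym^{k-2}M$ by $[a,b]\mapsto P(a,b)$. The orientation of triangles defines a generator $\eu$ of $\Ext^1_{\GL(M)}(\St(M),\det)$. Our two boundary classes are
\[
z_1(P)=\bd\,\iota_{1*}(\widehat P\otimes\eu),\qquad z_2(P)=\bd\,\iota_{2*}(\eu\otimes\widehat P).
\]

Finally we lift the residue to chains. Let $S_\bullet$ be the complex of ordered simplices on the integral points of $\Sigma$. Then $J_\Pi=T(\Pi)\otimes T(\bL)\otimes S$ is a projective resolution of $\St_L$ over $\Gamma_\Pi$.

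Let $B$ be a finite set of cusps of a rank two lattice. We define a subcomplex $T(B)$ as follows. It is zero if $|B|\le1$. It is the edge joining the cusps if $B$ consists of two Farey neighbours. Otherwise it is the polygon formed by the triangles whose interiors meet the convex hull of $B$. For a finite set $A$ of primitive vectors of $\Lambda$, put
\[
J_\Pi(A)=T(A\cap\Pi)\otimes T(\overline A)\otimes S,
\]
where $\overline A$ is the image of $A\smallsetminus\Pi$ in $\bL$. This complex increases with $A$, vanishes for almost all $\Pi$, and resolves a subspace of $\St_L$.

The boundary of a cell $x$ involves only chords of $x$. So by induction on the degree, averaging over finite stabilizers, we obtain a $\Gamma$-equivariant chain map
\[
\phi:(\widetilde K_2\to K_1\to K_0)\longrightarrow\bigoplus_\Pi J_\Pi
\]
which lifts the residue and satisfies $\phi(x)_\Pi\in J_\Pi(\text{chords of }x)$. It does not depend on $k$.

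\section{The main result}

\begin{thm}\label{main}
Let $k\ge12$ be even.
\begin{enumerate}[(i)]
\item The map $P\mapsto e_P$ induces an isomorphism $E_k\simeq\ls_{k,4}/\bb_k$.
\item If $g$ is a Hecke eigenform of weight $k$ and $P=P_g$, then
\[
\rho_P\equiv\frac{\pi^2}{2}\,\frac{L(g,k-3)}{L(g,k-1)}\;e_P\pmod{\bb_k\otimes\C}.
\]
\end{enumerate}
\end{thm}

We show that $e_P$ represents $z_1(P)$, and that $\rho_P$ represents $z_2(P)$ up to a correction coming from $f_3$. We then pair both classes with an Eisenstein series. Below, a \emph{constant} is a number independent of $k$, $P$ and $g$.

\begin{prop}\label{pe}
There is a constant $\kappa$ such that $z_1(P)=\kappa\,[e_P]$.
\end{prop}

\begin{proof}
We first write down a cocycle $c$ on $J_{\Pi,3}$ representing $\iota_{1*}(\widehat P\otimes\eu)$. For an edge $[a,b]$ of $\Pi$, put
\[
m_{a,b}=-\frac{P(a,b)}{ab}\,a^*b^*.
\]
The substitution $a^*\mapsto b$, $b^*\mapsto-a$ sends it to $P(a,b)$. So the sum of these elements around a triangle $\Delta'$ equals $Im_{\Delta'}$ for a unique $m_{\Delta'}\in\Sym^{n-1}\Pi\otimes\Pi^*$. For a triangle $\Delta$ of $\bL$, which orients $\bL$, set
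\[
c([a,b]\otimes\Delta\otimes\sigma)=\int_\sigma\eta(m_{a,b}),\qquad
c(\Delta'\otimes\Delta\otimes\sigma)=\pm\int_\sigma\theta(m_{\Delta'}),
\]
where $\sigma$ is a simplex of dimension $2$, resp.\ $1$. Let $c$ vanish on the terms involving $T_0(\bL)$. By (\ref{dtheta}) and Stokes' formula, $c$ is a cocycle for the appropriate sign. Its values lie in $W_1=\Sym^{n-1}\Pi\cdot\Lambda_\Q$.

For $y\in Z$, write $\phi(y)_\Pi=\partial j$ and set $F(y)_\Pi=c(j)$. This is independent of $j$, and $\sum_\Pi F(\cdot)_\Pi$ represents $z_1(P)$. If $y$ involves only chords in $A$, we may take $j\in J_\Pi(A)$.

\medskip
\emph{The map $F$ vanishes on $\mathcal R$.} Let $y=r\wedge(-e,e)$, where $\Lambda=M\oplus\Z e$ and $r$ is a relation of $\D(M)$. If $\Pi\subset M$, then the chords give at most two cusps of $\bL$, and these are neighbours. No triangle $\Delta$ occurs, so $F(y)_\Pi=0$. Otherwise $J_\Pi(A)=0$ unless $\Pi=\langle a,e\rangle$ with $a\in M$, and then $F(y)_\Pi$ is a multiple of $P(a,e)/ae$. The reflection which fixes $M$ and negates $e$ fixes $y$ and negates this polynomial. So again $F(y)_\Pi=0$.

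\medskip
Thus each $F(\cdot)_\Pi$ is a function of pentagons satisfying (a) and (b). It vanishes on a pentagon unless $\Pi$ is spanned by two of its chords. Every permutation of the vertices, or of the sides, of a pentagon is induced by an element of $\Gamma$. There are three cases.

\emph{Two chords with no common vertex.} Call the vertices $A,A',B,B',C$, and let $\Pi=\langle a,b\rangle$ with $a=A'-A$ and $b=B'-B$. List the vertices starting at $C$, followed by a word $w$ in the other four. Only the edge $[a,b]$ occurs in $j$, so the value is $\kappa_wP(a,b)/ab$ with a constant $\kappa_w$. By (b), $\sum\kappa_ww$ is a Lie polynomial. By equivariance it is odd under both $(AA')$ and $(BB')$.

The character of the multilinear Lie polynomials in four letters is $6$, $0$, $-2$ on the identity, a transposition and a double transposition. So these two conditions define a line, and
\[
\sum\kappa_ww=\kappa'\,[[A,A'],[B,B']].
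\]
Hence the value is zero unless both chords are sides, and on $\Pi=\langle u_i,u_{i+2}\rangle$ it is $\kappa'P(u_i,u_{i+2})/u_iu_{i+2}$.

\emph{A triangle containing one side.} Here $\Pi=\langle u_0,u_1+u_2\rangle$. Keep $u_0$ first and permute the other sides. By the first case, the value is zero unless $1,2$ are adjacent and $3,4$ are adjacent. Shuffling $3$ into $124$, and $2$ into $134$, shows that the value on $1234$ is odd under both $(u_1u_2)$ and $(u_3u_4)$. These transpositions fix $\Pi$ pointwise and have different $(-1)$-eigenlines. So no non-zero element of $W_1$ is odd under both, and the value is zero.

\emph{A triangle containing two sides.} Write the pentagon as $(a,b,p,q,r)$, with $\Pi=\langle a,b\rangle$. Call its vertices $A_0,A_1,A_2,B,C$, so that $q=C-B$. Shuffle $C$ into $A_1A_2B$. Two of the four terms vanish by the second case, so the value is odd under $(BC)$. As it lies in $W_1$, it equals $qH$ with $H\in\Sym^{n-1}\Pi$. By equivariance the same $H$ serves for all orderings of $p,q,r$. Shuffling $p$ into $bqr$ now gives
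\[
\kappa'\,\frac{P(a,b)}{ab}+(q+p+r)H=0,\qquad\text{so}\qquad H=\kappa'\,\frac{P(a,b)}{ab\,(a+b)}.
\]

Summing over all planes gives $\pm\kappa'$ times formula (\ref{eP}).
\end{proof}

Let $\Q[\mathbb P]$ be the permutation module on the lines of $\Lambda$. It maps to $W$ by $[\Z e]\mapsto e^n$. We call the image of $\Ext^3_\Gamma(\St,\Q[\mathbb P])$ in $\Ext^3_\Gamma(\St,W)$ the space of \emph{line classes}.

\begin{prop}\label{prho}
There are a constant $\kappa_2\ne0$ and a line class $\nu$, not in the image of (\ref{inj}), such that
\[
[\rho_P]\in\kappa_2\,z_2(P)+\Q\nu\qquad\text{for all }P\in E_k.
\]
\end{prop}

\begin{proof}
We use \'Ecalle's solutions with poles \cite{Eca}, made explicit in low depth in \cite{Br2}. Up to signs depending on conventions, put
\[
s_1=\frac1{2u_1},\qquad s_2=\frac{u_1-u_2}{12\,u_1u_2(u_1+u_2)} .
\]
The cited result is that $\chi_i=\exp(\ad(s_1+s_2))\,u_1^{2i}$ satisfies the double shuffle equations up to depth three, including those for two powers of $y$.

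The depth two terms of $f_{2i+1}$ and $\chi_i$ agree, since their difference is a solution of (a) and (b) of odd degree. Let $\varphi_i$ be the depth three term of $f_{2i+1}-\chi_i$. For $i\ge2$ it satisfies (a) and (b). The element $f_3$ fails the stuffle equation for $y*y^2$ by a non-zero number. So $\varphi_1$ satisfies (a), but satisfies (b) only up to non-zero constants. We write $\epsilon(r)\in\Q$ for its value on a relation $r$. All the $\varphi_i$ are even and invariant under rotation: for $\varphi_1$ this holds modulo constants, and hence exactly, because these symmetries have finite order.

Since $\exp\ad(s_1+s_2)$ preserves brackets, $\sum_{i<j}a_{ij}\{\chi_i,\chi_j\}=0$. Subtracting this from the period polynomial element gives
\begin{equation}\label{rho}
\rho_P=\sum_{i,j}a_{ij}\{\varphi_i,u_1^{2j}\}.
\end{equation}
Let $C^0$ be the fraction field of $\OO$. Define $\Phi:\widetilde K_2\to C^0$ by
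\[
\Phi(x\wedge(-e,e))=\sum a_{ij}\,\varphi_i(x)\,e^{2j},
\]
and by zero on products of two triangles. By (\ref{rho}), $\Phi(\tilde\delta x)=\rho_P(x)$ for each pentagon $x$. On $\mathcal R$ we have $\Phi(r\wedge(-e,e))=a\,\epsilon(r)\,e^n$, where $a$ is the coefficient of $X^2Y^n$ in $P$. Hence $\Phi$ maps $Z$ to $W$.

\medskip
\emph{The class $\nu$.} Define $\nu:Z\to\Q[\mathbb P]$ by $\tilde\delta x\mapsto0$ and $r\wedge(-e,e)\mapsto\epsilon(r)[\Z e]$. To see that this is well defined, note that its composite with $[\Z e]\mapsto e^n$ is $(\Phi-\rho_P)/a$ whenever $a\neq0$. By (\ref{lambda}), such a $P$ exists for all large even $n$. The $n$-th powers of finitely many distinct lines are independent for large $n$, so $\nu$ is well defined. We obtain a line class with
\[
[\Phi|_Z]=[\rho_P]+a\,\nu .
\]
If $\nu$ were in the image of (\ref{inj}), some $\Gamma$-map $\Phi':\widetilde K_2\to W$ would agree with it on $\mathcal R$. The coefficient of $e^n$ in $\Phi'(x\wedge(-e,e))$ is a number independent of $x$. Equation (a) forces this number to be zero, and then $\epsilon=0$, which is false.

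\medskip
\emph{The class of $\Phi|_Z$.} Let $0\to\OO\to C^0\to C^1\to C^2\to\cdots$ be the Cousin resolution of $\OO$. Thus $C^1$ is the sum of the spaces of polar parts along prime divisors. We write $[h]_u$ for the polar part of $h$ along $u=0$. Define a function of oriented triangles by
\[
\vartheta(u_0,u_1,u_2)=\sum_{i\in\Z/3}\Bigl[\frac1{u_{i-1}u_i}\Bigr]_{u_i}\in C^1 .
\]
It is even and antisymmetric. We claim that the polar part of $\varphi_i$ is $\pm\frac1{12}\{\vartheta,u_1^{2i}\}$, where the bracket is the transpose of $\delta$.

By (\ref{DF}), $\{s_1,u_1^{2i}\}$ is a polynomial, and $\{s_1,\{s_1,u_1^{2i}\}\}$ has a pole only along $u_0=0$. Also, with $h(u)=u^{2i}$,
\begin{align*}
\{s_2,h\}={}&s_2(u_1,u_2)\bigl(h(u_3)-h(u_0)\bigr)+s_2(u_2,u_3)\bigl(h(u_0)-h(u_1)\bigr)\\
&+s_2(u_1+u_2,u_3)\bigl(h(u_1)-h(u_2)\bigr)+s_2(u_1,u_2+u_3)\bigl(h(u_2)-h(u_3)\bigr).
\end{align*}
Neither this function nor $\{\vartheta,h\}$ has a pole along a diagonal of the quadrilateral. Along $u_2=0$ only the first two terms contribute, and $12s_2$ has the same polar parts as $\vartheta$ along each of its two arguments. This proves the claim along $u_2=0$. It follows along the other sides by rotation invariance.

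Define $\Psi:K_1\to C^1$ by $\Psi(\Delta\wedge(-s,s)\wedge(-t,t))=\vartheta(\Delta)P(s,t)$. By the claim and the three-term relation for $P$, the polar part of $\Phi$ is $\pm\frac1{12}\Psi\circ\delta$. Let $B$ be the image of $\partial:C^1\to C^2$. Then $[\Phi|_Z]$ is $\pm\frac1{12}$ times the product of $[\partial\Psi]\in\Ext^1_\Gamma(\St,B)$ with the class of
\[
0\to\OO\to C^0\to C^1\to B\to0 .
\]

For each plane, $Q\mapsto\partial[Q/ab]_a$ embeds $U_2$ in $B$. The three terms of $\vartheta(\Delta)$ have the same image under $\partial$. Among the planes spanned by chords of $\Delta\wedge(-s,s)\wedge(-t,t)$, only the plane of $\Delta$ contains a triangle of chords. Hence $\partial\Psi$ is $\pm3$ times the pull-back by $\phi$ of the cocycle $\eu\otimes\widehat P$.

It remains to restrict the above extension to $U_2$ and to $N$. Lift $Q$ to the invariant function $[Q_p/ab]_a$ on $\Sigma$. By (\ref{cech}), its differential is the polar part of $\mu_2/a$, and $\dd(\mu_2/a)=\iota_2(Q)$. So the restriction is $\pm\iota_2$. By Lemma \ref{pair}, $[\Phi|_Z]=\pm\frac14z_2(P)$.
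\end{proof}

We now construct the Eisenstein class. Regard $g\in S_k$ as a function of lattices in $\C$, homogeneous of degree $-k$. Given a plane $\Pi'$ and a metric, there are, up to scalars, two linear maps $\xi:\Lambda_\R\to\C$ which vanish on $\Pi'^\perp$ and are conformal on $\Pi'$. They define two submersions from $\mathcal X$ to $\mathbb P^3(\C)$. Let $\Omega=\sum(-1)^i\xi_i\,\dd\xi_1\cdots\widehat{\dd\xi_i}\cdots\dd\xi_4$. For $G\in W$, the form
\[
G(\xi)\,g(\xi\Pi')\,\Omega
\]
is homogeneous of degree $n-k+4=0$. So it is a holomorphic form of top degree on an open subset of $\mathbb P^3$. Let $\omega_{\Pi'}(G)$ be the sum of its two pull-backs to $\mathcal X$. This form is closed. Since $g$ is cuspidal, its norm satisfies
\begin{equation}\label{est}
|\omega_{\Pi'}(G)|\ll|G|\,\vol(\Lambda)\,\vol(\Pi')^{-k/2}.
\end{equation}
There are $O(T^4)$ planes of covolume at most $T$ \cite{Schm}, and $k/2>4$. Hence $\E_g=\sum_{\Pi'}\omega_{\Pi'}$ converges absolutely, and defines a class in $H^3(\Gamma,W^*\otimes\det)\otimes\C$.

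The same construction for a lattice of rank two gives the Eichler--Shimura form $\omega_g$. We write $(P,g)$ for its pairing with $\widehat P$. The polynomial $X^{k-2}-Y^{k-2}$ is a boundary symbol and pairs to zero with cusp forms. So, for normalized eigenforms $g$ and $h$, Haberland's formula \cite{KZ} shows that
\begin{equation}\label{orth}
(P_h,g)\ne0\iff g=h .
\end{equation}

\begin{prop}\label{peis}
The class $\E_g$ pairs to zero with every line class. There are non-zero constants $C_1,C_2$ such that, for every eigenform $g$,
\[
\langle z_1(P),\E_g\rangle=C_1\,(P,g),\qquad
\langle z_2(P),\E_g\rangle=C_2\,\frac{L(g,k-3)}{L(g,k-1)}\,(P,g).
\]
\end{prop}

\begin{proof}
By (\ref{dual}) and Shapiro's lemma, a line class is represented by a finite cycle in the quotient of $\mathcal X$ by the stabilizer of a line $\Z e$, with coefficient $e^n$. Deform the metrics by multiplying lengths along $e$ by $\varepsilon\le1$. This preserves the class of the cycle and does not increase its volume. It multiplies $|e^n|\vol(\Lambda)$ by $\varepsilon^{n+1}$, and each $\vol(\Pi')$ by at least $\varepsilon$. By (\ref{est}) the pairing is $O(\varepsilon^{k/2-3})$, so it is zero.

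For the two formulas we apply Lemma \ref{pair}. By the K\"unneth formula, we need only the class of $\int_{N\backslash\Sigma}\iota_1\wedge\E_g$ on $\SL(\Pi)$, and the class of $\int_{N\backslash\Sigma}\iota_2\wedge\E_g$ on $\SL(\bL)$. We split the sum according to the rank of $\Pi'\cap\Pi$.

\medskip
\emph{Rank two.} Here $\Pi'=\Pi$ and $\xi(s_p)=\xi(t_p)=0$, so $\iota_2$ contributes nothing. Normalize $\xi(a)=\tau$ and $\xi(b)=1$. Then
\[
\Omega=\pm\dd\tau\wedge(\tau\alpha_1+\alpha_2)\wedge(\tau\beta_1+\beta_2).
\]
Wedge the last two factors with $\eta(a^{*2})$, $\eta(a^*b^*)$ and $\eta(b^{*2})$. The results are $-2$, $2\tau$ and $-2\tau^2$ times $\alpha_1\wedge\alpha_2\wedge\beta_1\wedge\beta_2$. This is $-2$ times the substitution $a^*\mapsto b$, $b^*\mapsto-a$. So $\iota_1$ contributes $\pm2\omega_g$.

\medskip
\emph{Rank one.} Let $N'$ be the stabilizer of $\Pi'$ in $N$. The group $N'_\R$ preserves $\iota_1$ and $\iota_2$, and acts on $\Pi'_\R$ through the whole unipotent group fixing $\Pi\cap\Pi'$. Averaging $\omega_{\Pi'}$ over the torus $N'\backslash N'_\R$ replaces $g$ by its constant term, which is zero. So these planes contribute nothing.

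\medskip
\emph{Rank zero.} The group $N$ acts freely on these planes. Its orbits correspond to the homomorphisms $\psi:\bL\to\Pi\otimes\Q/\Z$, and $\Pi'$ projects isomorphically onto $\ker\psi$.

The orbit of $\Pi'$ contributes $\int_\Sigma\iota_1\wedge\omega_{\Pi'}$ to the first integral. This is invariant under $\SL(\Pi_\R)$, acting trivially on $\Pi'$. The sum over orbits is therefore a closed $\SL(\Pi_\R)$-invariant $1$-form on $\mathbb H(\Pi)$ with values in a finite-dimensional representation. Its class is zero, since $H^1(\mathfrak{sl}_2,\mathrm{SO}_2;U_1^*)=0$. This proves the first formula.

For $\iota_2$ we compute a residue. Evaluate polynomials at $\xi$, so that $a$ and $b$ become homogeneous coordinates on $\mathbb P^3$. Put $\varrho=|a|^2/(|a|^2+|b|^2)$ and
\[
\gamma=\varrho\,\frac{\mu_2}{a}-(1-\varrho)\,\frac{\mu_1}{b}+\frac{Q_p}{ab}\,\bar\partial\varrho .
\]
This form is smooth away from $a=b=0$. There, (\ref{cech}) gives
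\[
\dd\bigl(\gamma\wedge g(\xi\Pi')\Omega\bigr)=\iota_2(Q)\wedge g(\xi\Pi')\Omega .
\]
The last term of $\gamma$ is $Q_p$ times the Bochner--Martinelli kernel
\[
\frac{\bar b\,\dd\bar a-\bar a\,\dd\bar b}{(|a|^2+|b|^2)^2},
\]
and the other two terms are too mildly singular to have a residue. So the equation of currents has an extra term, namely $\pm(2\pi i)^2$ times the form $Q(\xi)g(\xi\Pi')\Omega_{\bL}$ on the line $a=b=0$.

Pull this equation back to $\mathcal X$. The locus $a=b=0$ becomes the locus where $\Pi'\perp\Pi$, which meets each fibre $\Sigma$ transversally in one point. The sign of the intersection is constant, because a tensor product of two real planes has a canonical orientation. The kernels are locally integrable, uniformly in $\Pi'$, since the real Grassmannian is compact. By (\ref{est}), the sum over $\Pi'$ of the primitives therefore converges to a current. This current is invariant under $N\rtimes\SL(\bL)$. Integrating over $N\backslash\Sigma$, we find that the second integral is cohomologous to $\pm4\pi^2\omega_{g'}$, where for a lattice $M\subset\C$
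\[
g'(M)=\sum_{\psi\in\Hom(M,(\Q/\Z)^2)}g(\ker\psi).
\]

A sublattice $M'\subset M$ of index $m$ lies in the kernel of exactly $m^2$ such $\psi$. If $g=\sum a_mq^m$, then the sum of $g(M')$ over these sublattices is $m^{1-k}a_m\,g(M)$. Summing $g(M')$ over all pairs $M'\subset\ker\psi$ in the two possible orders gives
\[
L(g,k-1)\,g'=L(g,k-3)\,g,
\]
all the sums being absolutely convergent. This proves the second formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{hor} and (\ref{dual}), $\Ext^3_\Gamma(\St,W)$ has dimension $1+\dim E_k$. The class $\nu$ is not in the image of (\ref{inj}), so $\dim\ls_{k,4}/\bb_k\le\dim E_k$.

By Propositions \ref{pe} and \ref{peis}, $\kappa\,\langle[e_P],\E_g\rangle=C_1(P,g)$. By (\ref{orth}), $\kappa\ne0$ and the map $P\mapsto[e_P]$ is injective. This proves (i). It also shows that the $\E_g$ separate the elements of $(\ls_{k,4}/\bb_k)\otimes\C$.

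Propositions \ref{prho} and \ref{peis} now give a constant $C$ such that
\[
\langle[\rho_P],\E_g\rangle=C\,\lambda(g)\,\langle[e_P],\E_g\rangle
\]
for all $P$ and all eigenforms $g$. If $P=P_h$, then by (\ref{orth}) every $\E_g$ annihilates $\rho_P-C\lambda(h)e_P$. So this element lies in $\bb_k\otimes\C$.

The even period polynomial of the discriminant form $\Delta$ is proportional to
\[
\tfrac{36}{691}(X^{10}-Y^{10})-X^2Y^2(X^2-Y^2)^3 .
\]
Hence $\lambda(\Delta)=\frac{691}{144}$ by (\ref{lambda}). Comparison with (\ref{wt12}) gives $C=1$.
\end{proof}

\begin{ex}
In weights $16$, $18$ and $20$, formula (\ref{lambda}) gives
\[
\lambda=\tfrac{3617}{720},\qquad\tfrac{43867}{9000},\qquad\tfrac{174611}{35280}.
\]
These agree with the coefficients computed in \cite{Br1}, which played no part in the proof. For instance, in depth four and modulo $\bb_{16}$,
\[
2\,\{f_3,f_{13}\}-7\,\{f_5,f_{11}\}+11\,\{f_7,f_9\}\equiv\tfrac{3617}{720}\,e_P .
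\]
The Bernoulli numerators come from the denominator of the extreme period $c_0$. As $k\to\infty$, the factors $\lambda(g)$ tend to $\pi^2/2$.
\end{ex}

Since $\lambda(g)\ne0$, the theorem can be read in both directions.

\begin{coro}
For every non-zero $P\in E_k$, the period polynomial element has depth exactly four, and its leading term is not a sum of brackets. Every $e_P$ is motivic. In weight $k$, the space $\ls_{k,4}$ coincides with the depth four graded piece of $\ds$ and with that of the motivic Lie algebra.
\end{coro}

\begin{proof}
By Theorem \ref{main}, $P\mapsto\rho_P$ also induces an isomorphism $E_k\simeq\ls_{k,4}/\bb_k$. Choose the $f_{2i+1}$ to be motivic. Then the $\rho_P$ and the elements of $\bb_k$ are leading terms of motivic elements, and together they span $\ls_{k,4}$.
\end{proof}

\begin{coro}
Conjectures 1 and 2 of \cite{Br1} hold in depth four and weight $k$. That is, in this bidegree, both for $\ls$ and for the depth-graded motivic Lie algebra, the map $P\mapsto e_P$ identifies $E_k$ with $H_1$, and $H_j=0$ for $j\ge2$.
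\end{coro}

\begin{proof}
The two Lie algebras agree in the bidegrees involved, by the previous corollary and the known results in lower depth. The statement on $H_1$ is Theorem \ref{main}(i). The vanishing comes from Theorems \ref{gon} and \ref{hor}. Indeed $K_0$ and $K_1$ are projective, so for $j=2,3,4$ the relevant part of $H_j(\ls\oplus\Q)$ is
\[
\Ext^{4-j}_\Gamma(\St,W)=H_{j+2}(\Gamma,W\otimes\det)=0,
\]
and $H_j(\ls)$ is a direct summand of $H_j(\ls\oplus\Q)$.
\end{proof}

\begin{rem}
The expectation recalled in \cite{BS}, that the period polynomial relations generate all relations in every depth, is not settled here. Our argument uses the exactness of the modular complex in rank four, and we make no claim about its exactness in higher rank.
\end{rem}

\end{document}
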